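# On the special values of the rigid analytic regulator in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogues for $K_2$ of the conjectures of Rubin–Stark and Gross, for curves of any genus over any global function field. The leading term at $s=0$ of the equivariant $L$-function is the rigid analytic regulator of a canonical integral element in an exterior power of $K_2$. We deduce a refined class number formula and a $p$-adic Beilinson formula. In rank one we get an Euler system and an infinite product for its regulator. No modularity is assumed and no prime is inverted.

## 1. Introduction and announcement of results

**Motivation 1.1.** Gross [10] conjectured a refinement of the class number formula in which logarithms of units are replaced by local reciprocity maps. Rubin [23] conjectured an integral form of Stark's conjecture in any rank. Over function fields these statements and their common refinement are theorems of Hayes [11], Tan [24] and Burns [3].

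Pál's rigid analytic regulator [20] makes it possible to ask for the same refinement of Beilinson's conjecture on $K_2$ of curves. In [22] Pál showed that its kernel is $p$-divisible and that the rank of its image is at most the predicted one. In [21] he related its values to $L$-functions for Drinfeld modular curves, and hence for elliptic curves over $\mathbb F_q(t)$ with split multiplicative reduction at infinity; see also Kondo and Yasuda [16]. These results depend on modular units and the Rankin–Selberg method. Besser and Raskind [2] raise the relation between regulators of this kind and $L$-functions as a general question.

We establish this relation for $K_2$ of arbitrary curves over global function fields, at any set of places of split semistable reduction and in any rank. We do not prove that the kernel of the regulator is finite. That is the case of Parshin's conjecture left open in [22], and our results are independent of it.

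**Notation 1.2.** Let $\mathbf k$ be a field with $q$ elements and of characteristic $p$. A bar denotes base change to an algebraic closure. For a smooth variety $U$ put
$$M(U)=H^0(U,K_{2,U})=H^2_{\mathcal M}(U,\mathbb Z(2)).$$
This group consists of the elements of $K_2$ of the function field whose tame symbol $t_C$ is trivial for every prime divisor $C\subset U$.

Call a reduced divisor $D$ on a smooth projective surface $Y$ *nodal* if each singular point is an ordinary double point whose branches are defined over its residue field. The vertices of the graph $\Gamma(D)$ are the components of $D$. Its oriented edges are the branches at the double points. The group $\mathcal H(\Gamma(D),\mathbb Z)$ of harmonic cochains is the first homology group of this graph. The *tame regulator* is
$$\partial:M(Y-D)\to\mathcal H(\Gamma(D),\mathbb Z),\qquad \partial\xi(e)=\deg(x)\operatorname{ord}_e(t_C\xi),$$
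where $e$ is a branch of the component $C$ at the point $x$.

**Notation 1.3.** Let $K$ be the function field of a smooth, projective, geometrically connected curve $B$ over $\mathbf k$. Let $X$ be a smooth, projective, geometrically connected curve over $K$. Choose a regular projective model $\pi:\mathfrak X\to B$ whose reduced fibres are nodal, with graphs $\Gamma_v$. Fix finite sets of places $S_0\subsetneq S$ and $T$ such that:

- $\pi$ is smooth over $V=B-S$, and $T$ is a non-empty subset of $V$;
- for $v\in S_0$ the fibre $\mathfrak X_v$ is split semistable, that is, it is reduced, its components are geometrically irreducible and its double points are rational.

Choose a spanning tree in $\Gamma_v$ for each $v\in S_0$. Let $e_1,\dots,e_r$ be the remaining edges, each with one orientation, and let $v_j$ be the place below $e_j$. We assume $r\ge1$. A place where $X$ is a Mumford curve of genus $g$ contributes $g$ edges.

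Let $L/K$ be a finite abelian extension with group $G$, unramified outside $S$, in which every $v\in S_0$ splits completely. Fix embeddings $L\subset K_v$ for these places. Put $U=\mathfrak X\times_BV_L$, where $V_L$ is the normalization of $V$ in $L$, and let $U_T\subset U$ be the preimage of $T$.

For $\xi\in M(U)$ we have the rigid analytic regulator $\{\xi\}(e_j)\in K_{v_j}^*$, which is recalled in Definition 2.1.

**Definition 1.4.** Let $L'\supseteq L$ be any finite abelian extension of $K$ unramified outside $S$, with group $G'$. Put $W=G'\times u^{\mathbb Z}$, where $u$ stands for $q^{-s}$. Define $\operatorname{rec}_v:K_v^*\to W$ as follows. Its first component is the reciprocity map, normalized so that uniformizers go to geometric Frobenius elements. Its second component is $u^{\deg(v)\operatorname{ord}_v}$.

For $v\notin S$ let $[v]\in W$ be the image of a uniformizer, and extend this notation multiplicatively to divisors. Let $P_v(t)\in\mathbb Z[t]$ be the numerator of the zeta function of $\mathfrak X_v$ over the residue field of $v$. Put
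$$\Theta_{L'}=\prod_{v\notin S}P_v([v])^{-1}\prod_{v\in T}P_v(q^{\deg v}[v])=\sum_{\mathfrak a}a(\mathfrak a)[\mathfrak a].$$
Here $\mathfrak a$ runs through the effective divisors on $V$, and the integers $a(\mathfrak a)$ come from expanding the Euler product. Sums and products over $\mathfrak a$ are always grouped by degree. By Lemma 4.2, $\Theta_{L'}$ is a polynomial in $u$, so it lies in $\mathbb Z[W]$.

Let $\Delta$ be the kernel of $W\to G$, and let $J$ be the kernel of $\mathbb Z[W]\to\mathbb Z[G]$. We identify $J/J^2$ with $\mathbb Z[G]\otimes\Delta$ by
$$\sum_w n_ww\longmapsto\sum_{\tau\in G}\tau\otimes\prod_{w\mapsto\tau}w^{n_w}.\tag{1.4.1}$$

**Definition 1.5.** Let $M_T$ be the kernel of $M(U)\to M(U_T)$. Let $E$ be the quotient of $M_T$ by the intersection of the kernels of all homomorphisms $M_T\to\mathbb Z$. It plays the role of the group of $(S,T)$-units. Define $G$-equivariant maps
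$$\operatorname{Reg}_j:M_T\to J/J^2,\qquad \operatorname{Reg}_j(\xi)=\sum_{\tau\in G}\tau^{-1}\otimes\operatorname{rec}_{v_j}\big(\{\tau\xi\}(e_j)\big).$$
We will see that they factor through $E$, and that $E$ is a free abelian group of finite rank.

Put $E^*=\operatorname{Hom}_{\mathbb Z[G]}(E,\mathbb Z[G])$. *Rubin's lattice* is
$$\textstyle\bigcap^rE=\operatorname{Hom}_{\mathbb Z[G]}\big(\bigwedge^r_{\mathbb Z[G]}E^*,\mathbb Z[G]\big)\subset\mathbb Q\otimes\bigwedge^r_{\mathbb Z[G]}E.$$
It equals $E$ when $r=1$, and $\bigwedge^rE$ when $L=K$. Write $\operatorname{Reg}_j=\sum_k\lambda_{jk}\otimes w_k$ with $\lambda_{jk}\in E^*$ and $w_k\in\Delta$. For $\epsilon\in\bigcap^rE$ set
$$\operatorname{Reg}_{L'}(\epsilon)=\sum_{k_1,\dots,k_r}\epsilon(\lambda_{1k_1}\wedge\dots\wedge\lambda_{rk_r})\prod_{j=1}^r(w_{k_j}-1)\in J^r/J^{r+1}.$$
For $\epsilon=\xi_1\wedge\dots\wedge\xi_r$ this is $\det(\operatorname{Reg}_j(\xi_i))$.

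We can now state the main result.

**Theorem 1.6.**

*(i) The group $E$ is free of finite rank, and the maps $\operatorname{Reg}_j$ factor through it. Every character of $G$ has multiplicity at least $r$ in $E\otimes\mathbb C$.*

*(ii) There is a unique $\epsilon_L\in\bigcap^rE$ whose components at the characters of multiplicity greater than $r$ vanish, and such that for every $L'$*
$$\Theta_{L'}\in J^r\qquad\text{and}\qquad\Theta_{L'}\equiv\operatorname{Reg}_{L'}(\epsilon_L)\pmod{J^{r+1}}.$$
*Its components at the characters of multiplicity $r$ are non-zero.*

For $L'=L$ only the valuation of the regulator appears, and we get the analogue of Rubin's conjecture. As $L'$ grows, the congruences involve the whole regulator.

**Corollary 1.7.** *Let $L=K$, and assume that $\Gamma_v$ is a tree for $v\in S-S_0$. Then $E$ has a basis $\xi_1,\dots,\xi_r$, and the torsion subgroup of the relative motivic cohomology group $H^3_{\mathcal M}(U,U_T;\mathbb Z(2))$ has finite order $h$. For a suitably oriented basis and every $L'$,*
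$$\Theta_{L'}\equiv h\cdot\det\big(\operatorname{rec}_{v_j}(\{\xi_i\}(e_j))-1\big)\pmod{J^{r+1}}.$$
*Let $\psi$ be a continuous homomorphism from the idèle class group of $K$ to $\mathbb Z_p$, unramified outside $S$. Then $\sum a(\mathfrak a)\psi(\mathfrak a)^i=0$ for $i<r$, and*
$$\frac1{r!}\sum_{\mathfrak a}a(\mathfrak a)\psi(\mathfrak a)^r=h\cdot\det\big(\psi(\{\xi_i\}(e_j))\big).$$

**Corollary 1.8.** *Assume $r=1$. Then $\epsilon_L$ is represented by an element of $M_T$. The classes $\epsilon_L$ are compatible under norms, and adding a place $v\notin S\cup T$ to $S$ multiplies $\epsilon_L$ by the image of $P_v([v])$ in $\mathbb Z[G]$. For every $\tau\in G$ and every $L'$,*
$$\operatorname{rec}_{v_1}\big(\{\tau\epsilon_L\}(e_1)\big)=\prod_{[\mathfrak a]\mapsto\tau^{-1}}[\mathfrak a]^{a(\mathfrak a)}.$$
*These equations determine $\{\tau\epsilon_L\}(e_1)$. In particular, if $K=\mathbf k(t)$ and $v_1=\infty$, then in $K_\infty^*/\mathbf k^*$*
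$$\{\epsilon_K\}(e_1)=\prod_{d\ge0}\ \prod_{\deg f=d}f^{-a(f)},$$
*where $f$ runs through the monic polynomials prime to $S$.*

**Methods 1.9.** Two things have to be supplied.

The first is the existence of enough elements in $K_2$ (Theorem 3.1). Kondo and Yasuda [15] proved this for elliptic curves, and Chida, Kondo and Yamauchi [5] for certain curves of $GL_2$ type; the higher genus problem is discussed in the introduction of [17]. We replace modular units by an average over pencils with rational base points. The argument is in the spirit of the Turán–Kubilius inequality and of Garland's method [8].

The second is a reciprocity law identifying the rigid analytic regulator with a Bockstein homomorphism at every prime, including $p$ (Proposition 4.7).

The passage from Bockstein homomorphisms to congruences follows the method used for units by Burns [3] and by Burns, Kurihara and Sano [4].

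**Contents 1.10.** The second chapter reviews the regulator and the facts we need from étale cohomology. The third constructs elements of $K_2$. The reciprocity law is proved in the fourth chapter, and the results above are deduced in the fifth.

## 2. Review of the regulator and of duality

**Definition 2.1.** Let $v\in S_0$, and let $\varpi$ be a uniformizer of $\mathcal O_v\subset K_v$. Let $\mathbb K$ be the $\varpi$-adic completion of the fraction field of $\mathcal O_v[[z]]$. For non-zero $f,g$ in this fraction field, take the product of their tame symbols over the open unit disc:
$$\operatorname{Res}\{f,g\}=\prod_{\mathfrak q\ne(\varpi)}N_{\kappa(\mathfrak q)/K_v}\big(t_{\mathfrak q}\{f,g\}\big).$$
Here $\mathfrak q$ runs through the primes of height one of $\mathcal O_v[[z]]$. By Proposition 3.2 of [22] and its proof, this extends by continuity to Kato's residue homomorphism $\operatorname{Res}:K_2(\mathbb K)\to K_v^*$. Moreover $\operatorname{Res}\{f,g\}$ tends to $1$, uniformly in $f$, as $g$ tends to $1$.

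Let $e$ be a branch of $\mathfrak X_v$ at a double point. The complete local ring at this point is $\mathcal O_v[[z,z']]/(zz'-\varpi)$, with $e$ given by $z'=0$. The completion of its fraction field along $e$ is $\mathbb K$. We define $\{\xi\}(e)$ to be the residue of the image of $\xi$ in $K_2(\mathbb K)$. For Mumford curves this is the regulator of [20]; see the proof of Theorem 6.10 of [22].

**Notation 2.2.** Let $\ell$ be any prime and let $\Lambda=\mathbb Z/\ell^n$. Put $\Lambda(i)=\mu_{\ell^n}^{\otimes i}$ if $\ell\ne p$, and $\Lambda(i)=W_n\Omega^i_{\log}[-i]$ if $\ell=p$. Cohomology is étale, and cohomology with $\mathbb Z_\ell$-coefficients is the limit over $n$. We use the same letter for an element of $K_2$ and its class in $H^2(\cdot,\Lambda(2))$. In this chapter and in the fourth, every sign $\pm$ depends only on conventions and possibly on $\ell$.

For a branch $e$ of a curve at a point $x$ of a smooth surface, let
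$$\operatorname{inv}_e:H^3(\cdot,\Lambda(2))\to H^2(\cdot,\Lambda(1))\to H^1(x,\Lambda)=\Lambda$$
be the composition of Kato's residue maps [14, §1], first along $e$ and then at $x$. It is compatible with henselization and completion.

The next lemma goes back to Kato's local class field theory [13]. We include the short proof.

**Lemma 2.3.** *In the situation of Definition 2.1 let $\chi\in H^1(K_v,\Lambda)$, and regard $\chi$ also as a character of $K_v^*$. Then*
$$\operatorname{inv}_e(\xi\cup\chi)=\pm\chi(\operatorname{Res}\xi)\qquad(\xi\in K_2(\mathbb K)).$$
*In particular $\deg(v)\operatorname{ord}_v\{\xi\}(e)=\pm\partial\xi(e)$ for $\xi\in M(U)$.*

**Proof.** Let $\xi=\{f,g\}$. If $f$ or $g$ is close enough to $1$, then the right side vanishes. So does the left side, because such an element is a norm from the cyclic extension of $\mathbb K$ defined by $\chi$. Hence we may assume that $f$ and $g$ lie in the fraction field of $\mathcal O_v[[z]]$.

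Kato's residue maps on this ring form a complex [14, §1]. So the invariants of $\xi\cup\chi$ at the primes of height one add up to zero. The class $\chi$ is unramified at each $\mathfrak q\neq(\varpi)$. By local class field theory the invariant there is $\pm\chi(N_{\kappa(\mathfrak q)/K_v}t_{\mathfrak q}\xi)$. This proves the formula. For the last claim take $\chi$ unramified. $\square$

**Definition 2.4.** Let $Y$ be a smooth projective surface over $\mathbf k$, let $D$ be a nodal divisor, and let $U=Y-D$. An edge $e$ at $x$ is a point of the punctured spectrum $Y_x^\circ$ of the henselian local ring at $x$. Let $F_e$ be the fraction field of the henselization of $Y_x^\circ$ at $e$. For a complex $\mathcal G$ on $U$ with extension by zero $\mathcal G_!$, the localization sequences give a map
$$\delta_e:H^i(F_e,\mathcal G)\to H^{i+1}_e(Y_x^\circ,\mathcal G_!)\to H^{i+2}_x(Y,\mathcal G_!)\to H_c^{i+2}(U,\mathcal G).$$
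It is natural in $\mathcal G$, so up to sign it commutes with cup product by classes on $U$.

Let $c_e\in H^1(D,\Lambda)$ be the class of the cochain on $\Gamma(D)$ dual to $e$. Naturality for the sequence $0\to\Lambda_!\to\Lambda_Y\to\Lambda_D\to0$ shows that $\delta_e(1)\in H^2_c(U,\Lambda)$ is, up to sign, the coboundary of $c_e$.

We will use the following known results.

**Theorem 2.5.**

*(i) For a smooth variety over $\mathbf k$ the map $H^i_{\mathcal M}(\cdot,\Lambda(2))\to H^i(\cdot,\Lambda(2))$ is bijective for $i\le2$.*

*(ii) For $U$ as in Definition 2.4, cup product and the trace $\operatorname{tr}:H^5_c(U,\Lambda(2))\to\Lambda$ give a perfect pairing between the finite groups $H^i(U,\Lambda(2))$ and $H^{5-i}_c(U,\Lambda)$. If $\ell\ne p$ and $j$ is an open immersion into $U$, the same holds for $H^i(U,j_!\Lambda(2))$ and $H_c^{5-i}(U,Rj_*\Lambda)$.*

*(iii) We have $\operatorname{tr}\circ\,\delta_e=\pm\operatorname{inv}_e$.*

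*(iv) If $C$ is a smooth projective curve over $\mathbf k$, then $M(C)$ is finite of order prime to $p$.*

**Proof.** Claim (i) rests on the theorems of Merkurjev–Suslin and Bloch–Gabber–Kato; see [9]. Claim (ii) is Poincaré duality for $\ell\ne p$, and Moser's duality for $\ell=p$; see [19] and [12, §0.2]. Claim (iii) is the comparison of localization maps with Kato's residue maps in [12, §0.3], applied to étale neighbourhoods of $x$. Claim (iv) is due to Bass and Tate [1]. $\square$

## 3. The image of the tame regulator

**Theorem 3.1.** *For every nodal divisor $D$ on a smooth projective surface $Y$ over $\mathbf k$, the map $\partial:M(Y-D)\to\mathcal H(\Gamma(D),\mathbb Z)$ has finite cokernel.*

**Notation 3.2.** In the next two statements $Y$ is a connected smooth projective surface over $\overline{\mathbf k}$. We fix a line bundle $\mathcal L$ whose global sections surject onto its sections over every subscheme of length at most $6$. In this chapter we put $n=\mathcal L^2$ and $|\mathcal L|=\mathbb P^N$.

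The letter $H$ denotes a smooth member of $|\mathcal L|$, which is necessarily irreducible. By taking base loci, we identify the lines through $H$ in $|\mathcal L|$ with the divisors in the linear system $\mathfrak d_H$ cut out on $H$.

**Lemma 3.3.** *Let $x\neq x'$ be points of $H$. Let $\Sigma$ be the variety of tuples $(x_3,\dots,x_n)$ such that $x+x'+x_3+\dots+x_n$ is a reduced member of $\mathfrak d_H$. Then $\Sigma$ is irreducible of dimension $N-3$.*

**Proof.** The system $\mathfrak d=\mathfrak d_H(-x-x')$ has dimension $N-3$, and every effective divisor of degree at most $4$ imposes independent conditions on it. So its general member is reduced and avoids $x$ and $x'$. Thus $\Sigma$ is an étale $S_{n-2}$-torsor over a dense open subset of $\mathfrak d$. We must show that its monodromy group is $S_{n-2}$.

The triples $(A,y_1,y_2)$ with $A\in\mathfrak d$, $y_1\ne y_2$ and $y_1+y_2\le A$ form a projective bundle over an irreducible variety. Hence the group is doubly transitive.

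Fix $y\in H$. A general member $A'$ of $\mathfrak d(-2y)$ is reduced and avoids $y$. The universal divisor is smooth, and it is finite and flat over $\mathfrak d$. Over the strict henselization of $\mathfrak d$ at $2y+A'$ it splits into $n-4$ sections and a double cover. This double cover is connected and regular, hence irreducible. So the group contains a transposition, and the lemma follows. $\square$

**Proposition 3.4.** *Let $\phi(H,x)$ be a real valued function on the pairs with $x\in H$. Assume that*
$$\sum_{x\in H\cap H'}\phi(H,x)=\sum_{x\in H\cap H'}\phi(H',x)$$
*whenever $H$ and $H'$ meet transversally. Then $\phi(H,x)$ depends only on $x$.*

**Proof.** Fix a model of $(Y,\mathcal L)$ over a finite field, and let $\mathbb F_Q$ be a large extension of this field. In this proof all points, members and lines are $\mathbb F_Q$-rational. Implied constants depend only on the model.

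Put $f(H,x)=\phi(H,x)-\mu(x)$, where $\mu(x)$ is the mean of $\phi(H,x)$ over the smooth members through $x$. Extend $f$ by zero to the singular members. Then $f$ satisfies the hypothesis of the proposition, and $\sum_{H\ni x}f(H,x)=0$ for every $x$. It is enough to show that $\|f\|^2=\sum f(H,x)^2$ vanishes for all large $Q$.

Call a line $\mathfrak l\subset|\mathcal L|$ *split* if it contains a smooth member and its base locus $Z_{\mathfrak l}$ consists of $n$ distinct rational points. Let $m_{\mathfrak l}$ be the number of its smooth members. The singular members form a closed subset of $|\mathcal L|$, so $m_{\mathfrak l}=Q+O(1)$. By hypothesis
$$s_{\mathfrak l}=\sum_{x\in Z_{\mathfrak l}}f(H,x)$$
does not depend on the smooth member $H\in\mathfrak l$. We estimate $\mathcal S=\sum_{\mathfrak l\text{ split}}m_{\mathfrak l}s_{\mathfrak l}^2$ from both sides.

*The lower bound.* Fix $H$. Let $\nu(x,x')$ be the number of split lines through $H$ whose base locus contains $x$ and $x'$. The varieties $\Sigma$ of Lemma 3.3 are the fibres of a single morphism of finite type, so the Lang–Weil estimate [18] holds uniformly for them. It also holds uniformly for the curves $H$. With $c=1/(n-2)!$ we get, for $x\ne x'$,
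$$\nu(x,x')=cQ^{N-3}\big(1+O(Q^{-1/2})\big),$$
$$\nu(x,x)=\frac1{n-1}\sum_{x'\ne x}\nu(x,x')=\frac{c}{n-1}Q^{N-2}\big(1+O(Q^{-1/2})\big).$$
By the Cauchy–Schwarz inequality, $(\sum_x|f(H,x)|)^2=O(Q)\sum_xf(H,x)^2$. Therefore
$$\begin{aligned}\sum_{\mathfrak l\ni H\text{ split}}s_{\mathfrak l}^2&=\sum_{x,x'}\nu(x,x')f(H,x)f(H,x')\\&=cQ^{N-3}\Big(\sum_xf(H,x)\Big)^2+\Big(\frac c{n-1}+O(Q^{-1/2})\Big)Q^{N-2}\sum_xf(H,x)^2.\end{aligned}$$
Summing over $H$ gives $\mathcal S\ge\frac c{2n}Q^{N-2}\|f\|^2$ for large $Q$.

*The upper bound.* The members through a point $x$ form a projective space $\mathbb P_x$ of dimension $N-1$. For any line $\mathfrak l\subset\mathbb P_x$ put $F(\mathfrak l,x)=\sum_{H\in\mathfrak l}f(H,x)$. Two points of $\mathbb P_x$ lie on exactly one line, and each point lies on $\kappa\le2Q^{N-2}$ lines. Since $f(\cdot,x)$ has sum zero,
$$\sum_{\mathfrak l\subset\mathbb P_x}F(\mathfrak l,x)^2=(\kappa-1)\sum_{H\ni x}f(H,x)^2.$$
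For a split line we have $m_{\mathfrak l}s_{\mathfrak l}=\sum_{x\in Z_{\mathfrak l}}F(\mathfrak l,x)$. So for large $Q$ the Cauchy–Schwarz inequality gives
$$\mathcal S\le\frac{2n}Q\sum_x\sum_{\mathfrak l\subset\mathbb P_x}F(\mathfrak l,x)^2\le4nQ^{N-3}\|f\|^2.$$
For large $Q$ the two bounds force $\|f\|=0$. $\square$

**Proof of Theorem 3.1.** Blowing up the singular points of the components of $D$ only subdivides some edges. So we may assume that the components are smooth.

A harmonic cochain $\gamma$ on $\Gamma(D)$ gives a Galois invariant rational harmonic cochain on $\Gamma(\overline D)$, with value $\gamma(e)/\deg(x)$ on the edges above an edge $e$ at $x$. If a non-zero multiple of the latter is a tame regulator over a finite extension of $\mathbf k$, then taking the norm gives a non-zero multiple of $\gamma$. Hence we may work over $\overline{\mathbf k}$, with $Y$ connected.

A *flag* is a pair $(C,x)$, where $C\subset Y$ is an integral curve and $x$ is a point of its normalization. For $\xi\in K_2(\overline{\mathbf k}(Y))$ let $\partial\xi$ be the finitely supported function $\operatorname{ord}_x(t_C\xi)$ on all flags. Regard $\gamma$ as a function on flags too. It is enough to find $\xi$ such that $\partial\xi$ is a non-zero multiple of $\gamma$. Indeed, the tame symbols of $\xi$ outside $D$ are then constants, hence roots of unity, so a multiple of $\xi$ lies in $M(Y-D)$.

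Let $\phi$ be a rational valued function on flags which is orthogonal to every $\partial\xi$. By linear algebra it suffices to show that $\phi$ is orthogonal to $\gamma$. Any function of $C$ alone is orthogonal to $\gamma$ and to every $\partial\xi$. So is any function of the image of $x$ in $Y$, because the Gersten sequence is a complex. We may therefore change $\phi$ by such functions.

For distinct smooth irreducible curves put
$$\Phi(C,C')=\sum_x(C\cdot C')_x\big(\phi(C,x)-\phi(C',x)\big),$$
and extend bilinearly. If the divisors of $f$ and $g$ have smooth components and no component in common, then orthogonality to $\partial\{f,g\}$ says that
$$\Phi(\operatorname{div}f,\operatorname{div}g)=0.\tag{3.1.1}$$

Add to $D$ a smooth transversal curve so that the sum $Z$ is ample. Put $\mathcal L=\mathcal O(mZ)$, with $m\geq2$ so large that:

- the condition of Notation 3.2 holds;
- $\mathcal L(-Z)$ is very ample and $H^1(Y,\mathcal L(-Z))=0$;
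- for each component $C$ of $Z$, of genus $g_C$, the bundle $\mathcal L_C=\mathcal L(C-Z)|_C$ has degree at least $2g_C+2$.

*Step 1: we may assume that $\phi$ vanishes on the smooth members of $|\mathcal L|$.* By (3.1.1), for distinct smooth members the number $\Phi(H_1-H_2,H_3)$ does not depend on $H_3$. It therefore has the form $\theta(H_1)-\theta(H_2)$. Subtract $\theta(H)/n$ from $\phi(H,\cdot)$. Then $\Phi(H,H')$ does not depend on $H$. As it is alternating, it is zero. By Proposition 3.4, $\phi(H,x)$ is a function of $x$, and we subtract this function.

*Step 2: $\phi$ is constant on each component of $Z$.* Apply (3.1.1) to the divisors $mZ-H''$ and $H-H'$. By Step 1 we find that $\sum_{C\subset Z}\phi(C,H|_C)$ does not depend on the smooth member $H$. Here $\phi(C,\cdot)$ is extended linearly to divisors.

Fix a component $C$. On every other component $C'$ fix a section of $\mathcal L_{C'}$ which does not vanish at the double points of $Z$. Together with any non-zero section of $\mathcal L_C$, these glue to a section $s$ of $\mathcal L|_Z$ vanishing at the double points.

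A general lift of $s$ to $Y$ has smooth zero locus. Outside $Z$ this holds because a singularity at a given point imposes three independent conditions on the lift. At a zero of $s$ in the smooth locus of $Z$, we can vary the normal derivative freely. At a double point, $s$ has a simple zero on a branch which does not lie in $C$.

It follows that $\phi(C,A)$ has the same value for all $A\in|\mathcal L_C|$. By Riemann–Roch, every effective divisor of degree $g_C+1$ is contained in a member of $|\mathcal L_C|$. So on such divisors $\phi(C,\cdot)$ factors through a function $\widetilde\phi$ on $\operatorname{Pic}^{g_C+1}(C)$. Every class of degree $g_C$ is effective, hence
$$\widetilde\phi(A+x-y)=\widetilde\phi(A)+\phi(C,x)-\phi(C,y)$$
for all $A$, $x$ and $y$. The class of $x-y$ has finite order, so iteration gives $\phi(C,x)=\phi(C,y)$.

A function which is constant on each component of $D$ is orthogonal to $\gamma$. $\square$

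## 4. The Bockstein reciprocity law

**Notation 4.1.** We return to the situation of the introduction and fix a prime $\ell$. Let $B_L$ be the normalization of $B$ in $L$. Choose a regular projective model $Y\to B_L$ of $X_L$ which agrees with $\mathfrak X\times_BB_L$ above $V\cup S_0$, and such that $D=Y-U$ is nodal. The embeddings $L\subset K_v$ make each $e_j$ an edge of $\Gamma(D)$. The edges $\tau e_j$, for $\tau\in G$, form the complement of a spanning forest in the part of $\Gamma(D)$ above $S_0$.

If $\ell\ne p$, let $j$ denote the inclusion of the complement of $T$ in $V$, and its base changes. If $\ell=p$, let $j$ be the identity. Put $\mathcal K^i=Rj_*j^*R^i\pi_*\Lambda$ on $V$.

Write $R=\mathbb Z_\ell[G]$ and $R'=\mathbb Z_\ell[G']$, and let $\varphi$ be the geometric Frobenius of $\mathbf k$. A finite $\Lambda[W]$-module defines a locally constant sheaf on $V$, on which the geometric Frobenius at $v$ acts by $[v]$.

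We will use the following consequence of SGA 1, X.2.4:

(4.1.1) For a reduced fibre, the specialization map from $H^1(\cdot,\Lambda)$ of the geometric fibre to that of the geometric generic fibre is injective.

**Lemma 4.2.**

*(i) We have $H^a_c(\overline V_{L'},\mathcal K^i)=0$ for $a\ne1$. The $R'$-module*
$$\Pi'=\varprojlim H^1_c(\overline V_{L'},\mathcal K^1)$$
*is finitely generated and projective. The analogous module for $L$ is $\Pi=\Pi'\otimes_{R'}R$.*

*(ii) For a finite $\Lambda[W]$-module $N$, the groups $H^1_c(V,\mathcal K^1\otimes N)$ and $H^2_c(V,\mathcal K^1\otimes N)$ are the kernel and the cokernel of $1-\varphi\otimes u$ on $\Pi'\otimes_{R'}N$. Up to sign, the connecting maps are those of the snake lemma.*

*(iii) We have $\Theta_{L'}=\vartheta\cdot\det_{R'}(1-u\varphi\mid\Pi')$. Here $\vartheta=1$ if $\ell\ne p$. If $\ell=p$, then $\vartheta$ is a unit of the $p$-adic completion $R'\langle u\rangle$ of $R'[u]$.*

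**Proof.** The sheaves $R^i\pi_*\Lambda$ on $V$ have free stalks and are compatible with reduction of coefficients. They have no sections with finite support, by (4.1.1) when $i=1$. Since $V$ is affine, $H^0_c$ vanishes.

If $\ell=p$, then $H^2_c$ vanishes because a proper curve over $\overline{\mathbf k}$ has $p$-cohomological dimension at most one. If $\ell\ne p$, then $H^2_c$ is dual to the group of sections of a lisse sheaf extended by zero across $T$. This vanishes as $T\ne\emptyset$. The higher groups vanish for the same reasons.

Thus $R\Gamma_c(\overline V,\mathcal K^i\otimes\Lambda[G'])$ is a perfect complex concentrated in degree one. The ring $\Lambda[G']$ is self-injective, so the cohomology of this complex is projective. The projection formula and the Hochschild–Serre spectral sequence now give (i) and (ii).

For $\ell\ne p$, claim (iii) is Grothendieck's trace formula. The extra Euler factors at $T$ come from $R^1j_*$.

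Let $\ell=p$. We use the following theorem of Emerton and Kisin [7]; see also [25]. The $L$-function of a lisse sheaf of free $R'$-modules on a variety equals, up to a unit of $R'\langle u\rangle$, the inverse determinant of $1-u\varphi$ on its complex of cohomology with compact support.

Let $Z(V,u)$ and $Z(\mathfrak X_V,u)$ be the $L$-functions of the sheaf $R'$ on $V$ and on $\mathfrak X_V=\pi^{-1}(V)$. Since $R^2\pi_*\Lambda=0$, the theorem shows that $Z(V,u)/Z(\mathfrak X_V,u)$ is a unit times $\det(1-u\varphi\mid\Pi')$. On the other hand
$$\prod_{v\notin S}P_v([v])^{-1}=Z(V,qu)\,Z(V,u)/Z(\mathfrak X_V,u).$$
Both $Z(V,qu)$ and the factors at $T$ lie in $1+pR'\langle u\rangle$. This proves (iii). $\square$

**Definition 4.3.** Put $\mathcal K^{\le1}=Rj_*j^*\tau_{\le1}R\pi_*\Lambda$. There are maps
$$R\pi_*Rj_*\Lambda\longleftarrow\mathcal K^{\le1}\longrightarrow\mathcal K^1[-1].$$
By Lemma 4.2, $H^a_c(V_L,\mathcal K^i)$ vanishes unless $a$ is $1$ or $2$. So we get maps
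$$\alpha:H^2_c(U,Rj_*\Lambda)\cong H^2_c(V_L,\mathcal K^{\le1})\to H^1_c(V_L,\mathcal K^1),$$
$$\iota:H^2_c(V_L,\mathcal K^1)\cong H^3_c(V_L,\mathcal K^{\le1})\hookrightarrow H^3_c(U,Rj_*\Lambda).$$
They are induced by maps of complexes on $V_L$. Hence for $\chi\in H^1(V_L,\Lambda)$ we have
$$\iota(\chi\cup\alpha y)=\pm\chi\cup y.\tag{4.3.1}$$

The cokernel of $\iota$ embeds in $H^1_c(V_L,\mathcal K^2)$. This group is zero if $\ell=p$. If $\ell\neq p$ it vanishes in the limit, since $\varprojlim H^1_c(\overline V_L,\mathcal K^2)$ is torsion-free of weights at least $2$. So $\iota$ identifies $\Pi_\varphi=\Pi/(1-\varphi)\Pi$ with $H^3_c(U,Rj_*\mathbb Z_\ell)$.

The class of $\xi\in M_T$ lifts to $\widetilde\xi\in H^2(U,j_!\mathbb Z_\ell(2))$. The lift is unique up to torsion, because $H^1(U_T,\mathbb Z_\ell(2))$ is finite by weights. Therefore we have a pairing
$$M_T\times\Pi_\varphi\to\mathbb Z_\ell,\qquad\langle\xi,y\rangle=\operatorname{tr}(\widetilde\xi\cup\iota y).$$
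An element $\tau\in G$ acts on $M_T$ by pull-back, and on $\Pi$ by push-forward along the same automorphism. So $\langle\tau\xi,y\rangle=\langle\xi,\tau y\rangle$.

**Proposition 4.4.** *The map $\partial$ identifies $E$ with a subgroup of finite index in $\mathcal H(\Gamma(D),\mathbb Z)$. The pairing factors through $E$ and induces an isomorphism of $R$-modules*
$$E\otimes\mathbb Z_\ell\cong\operatorname{Hom}_R(\Pi_\varphi,R),\qquad\xi\mapsto\Big(y\mapsto\sum_\tau\langle\tau\xi,y\rangle\tau^{-1}\Big).$$

**Proof.** Let $\rho$ be the first Betti number of $\Gamma(D)$. For a smooth projective variety over $\mathbf k$, the groups $H^i(\cdot,\mathbb Q_\ell)$ vanish for $i\ge2$, and $H^1$ comes from the constant field. This follows from the Weil conjectures, in their crystalline form when $\ell=p$ [6]. Applying it to $Y$ and to the normalization of $D$ we get
$$H^3_c(U,\mathbb Q_\ell)\cong H^2(D,\mathbb Q_\ell)\cong H^1(\Gamma(D),\mathbb Q_\ell).$$
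By duality $\mathbf H=H^2(U,\mathbb Z_\ell(2))$ is finitely generated of rank $\rho$.

Theorem 2.5(i) gives exact sequences
$$0\to M(U)/\ell^n\to H^2(U,\Lambda(2))\to H^3_{\mathcal M}(U,\mathbb Z(2))[\ell^n]\to0.$$
So the $\ell$-adic completion of $M(U)$ embeds in $\mathbf H$. The cokernel lies in a Tate module, so it is torsion-free.

By taking residues, $\partial$ extends to a $\mathbb Z_\ell$-linear map on $\mathbf H$. By Theorem 3.1 the image of $M(U)\otimes\mathbb Z_\ell$ under this map already has rank $\rho$. We conclude that $M(U)\otimes\mathbb Z_\ell\to\mathbf H$ is surjective, and that $\operatorname{Ker}(\partial)\subset M(U)$ has finite image in $\mathbf H$.

The group $\operatorname{Ker}(\partial)$ is a direct summand of $M(U)$, so its completion is finite. It therefore has no non-zero homomorphism to $\mathbb Z$. By Theorem 2.5(iv), $M_T$ has finite index prime to $p$ in $M(U)$. Hence $E=\partial(M_T)$, and the pairing factors through $E$.

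If $\ell\ne p$, then $M(U_T)\otimes\mathbb Z_\ell$ embeds in $H^2(U_T,\mathbb Z_\ell(2))$, by Theorem 2.5(i) and (iv). So for every $\ell$ the group $M_T\otimes\mathbb Z_\ell$ maps onto the image of $H^2(U,j_!\mathbb Z_\ell(2))$ in $\mathbf H$. By duality, the quotient of this image by its torsion is $\operatorname{Hom}(\Pi_\varphi,\mathbb Z_\ell)$.

Thus $E\otimes\mathbb Z_\ell\to\operatorname{Hom}(\Pi_\varphi,\mathbb Z_\ell)$ is a surjection between free modules of rank $\rho$, hence an isomorphism. The displayed formula is the usual identification of the target with $\operatorname{Hom}_R(\Pi_\varphi,R)$. $\square$

**Definition 4.5.** Let $b_j\in\Pi^\varphi=\operatorname{Ker}(1-\varphi\mid\Pi)$ be the image under $\alpha$ of the class $\delta_{e_j}(1)$.

Put $\mathcal P=\Pi'\otimes_{R'}\mathbb Z_\ell[W]$. Then $\mathcal P/J\mathcal P=\Pi$ and $J\mathcal P/J^2\mathcal P=\Pi\otimes\Delta$. Given $b\in\Pi^\varphi$, choose a lift $\widetilde b\in\mathcal P$. The element $(1-u\varphi)\widetilde b$ lies in $J\mathcal P$, and its image
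$$\beta(b)\in\Pi_\varphi\otimes\Delta$$
does not depend on the lift. We call $\beta$ the Bockstein homomorphism.

**Lemma 4.6.** *The elements $b_1,\dots,b_r$ are a basis of a free direct summand of the $R$-module $\Pi$.*

**Proof.** For a finitely generated $R$-module $N$ without $\ell$-torsion we have $\operatorname{Ext}^1_R(N,R)=\operatorname{Ext}^1_{\mathbb Z_\ell}(N,\mathbb Z_\ell)=0$. So it is enough to show that the elements $\tau b_j$ are linearly independent in $\Pi/\ell\Pi$.

Take $\Lambda=\mathbb F_\ell$, and let $\mathcal F$ be the first direct image of $\Lambda$ under $\overline Y\to\overline B_L$. The map $H^1_c(\overline V_L,\mathcal F)\to\Pi/\ell\Pi$ is injective, because $j_*j^*\mathcal F=\mathcal F$ on $\overline V_L$. By Definition 2.4, up to sign $\tau b_j$ is the image of $c_{\tau e_j}$ in the exact sequence
$$H^0(\overline B_L,\mathcal F)\to\bigoplus_{w\text{ above }S}H^1(\overline Y_w,\Lambda)\to H^1_c(\overline V_L,\mathcal F).$$

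A linear relation therefore gives a global section of $\mathcal F$ whose stalks above $S$ are given by the corresponding combination of the $c_{\tau e_j}$. These stalks vanish above $S-S_0$. This set is non-empty, so the section vanishes at every generic point. By (4.1.1) it vanishes above $S_0$ too.

The fibres above $S_0$ are split, so the first cohomology of each of their graphs embeds in that of the geometric fibre. The classes $c_{\tau e_j}$ form a basis of the cohomology of these graphs. Hence the relation is trivial. $\square$

**Proposition 4.7.** *There is a sign $\eta$, depending at most on $\ell$, such that for every $\xi\in M_T$ and every $j$*
$$\langle\xi,\beta(b_j)\rangle=\eta\cdot\operatorname{rec}_{v_j}\big(\{\xi\}(e_j)\big)\qquad\text{in }\mathbb Z_\ell\otimes\Delta.$$

**Proof.** It is enough to check this after applying an arbitrary homomorphism $\psi:\Delta\to\Lambda$, for arbitrary $n$. Such a $\psi$ defines a class $\chi\in H^1(V_L,\Lambda)$. The corresponding character of $K_{v_j}^*$ is $\psi\circ\operatorname{rec}_{v_j}$.

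Pushing out $\Lambda[W]/J^2$ along $\psi$ gives an extension of finite $W$-modules
$$0\to\Lambda[G]\to N_\psi\to\Lambda[G]\to0.$$
Tensor it with $\mathcal K^1$, and consider the connecting map $H^1_c(V_L,\mathcal K^1)\to H^2_c(V_L,\mathcal K^1)$. By Lemma 4.2(ii) it sends $b_j$ to $\pm\psi(\beta(b_j))$.

On the other hand, $N_\psi$ is induced from the extension of $\Lambda$ by $\Lambda$ over $\Delta$ with class $\psi$. By Shapiro's lemma the connecting map is therefore, up to sign, cup product with $\chi$. Using (4.3.1), the naturality of $\delta_{e_j}$, Theorem 2.5(iii) and Lemma 2.3 in turn, we get
$$\begin{aligned}\psi\langle\xi,\beta(b_j)\rangle&=\pm\operatorname{tr}\big(\xi\cup\chi\cup\delta_{e_j}(1)\big)=\pm\operatorname{tr}\delta_{e_j}(\xi\cup\chi)\\&=\pm\operatorname{inv}_{e_j}(\xi\cup\chi)=\pm\psi\big(\operatorname{rec}_{v_j}(\{\xi\}(e_j))\big).\end{aligned}$$
None of the signs depends on $\psi$, $\xi$ or $j$. $\square$

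## 5. The special values of the rigid analytic regulator

**Proof of Theorem 1.6.** By Proposition 4.4, $E$ is free of finite rank. The group $\Delta$ is finitely generated. So Propositions 4.4 and 4.7, applied for all $\ell$, show that the maps $\operatorname{Reg}_j$ factor through $E$.

For $L'=L$ we have $J=(u-1)$ and $\operatorname{Reg}_j=o_j\otimes u$. By Lemma 2.3,
$$o_j(\xi)=\pm\sum_\tau\partial(\tau\xi)(e_j)\,\tau^{-1}.$$
A harmonic cochain can take arbitrary values on the complement of a spanning forest. So by Proposition 4.4 the map
$$(o_1,\dots,o_r):E\otimes\mathbb Q\to\mathbb Q[G]^r$$
is surjective. This proves (i).

Let $\mathbf e\in\mathbb Q[G]$ be the sum of the idempotents of the characters of multiplicity exactly $r$. On the $\mathbf e$-part the map above is bijective. Hence so is
$$\textstyle\operatorname{Reg}_L:\mathbf e\big(\mathbb Q\otimes\bigcap^rE\big)\to\mathbf e\,\mathbb Q[G]\cdot(u-1)^r.\tag{5.1}$$
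This gives the uniqueness in (ii).

Now fix $L'$ and $\ell$. Add to $\Pi'$ a projective module on which $\varphi=0$, so that $\Pi'$ becomes free, say of rank $m$. This changes neither $\Pi^\varphi$, $\Pi_\varphi$ and $\beta$, nor the determinant of $1-u\varphi$.

The rings $R$ and $R'$ are semilocal. So by Lemma 4.6 we can extend $b_1,\dots,b_r$ to a basis of $\Pi$, and lift this to a basis $\widetilde b_1,\dots,\widetilde b_m$ of $\Pi'$. Put $A_i=(1-u\varphi)\widetilde b_i\in\mathcal P$, and let $\overline A_i$ be its image in $\Pi$. The vectors $A_1,\dots,A_r$ lie in $J\mathcal P$. Therefore $\Pi_\varphi$ is the quotient of $\Pi$ by $\overline A_{r+1},\dots,\overline A_m$.

Consider the alternating form
$$d(y_1,\dots,y_r)=\det(y_1,\dots,y_r,\overline A_{r+1},\dots,\overline A_m)\in R.$$
It factors through $\Pi_\varphi$ modulo torsion. By Proposition 4.4 this quotient is $E^*\otimes\mathbb Z_\ell$, so
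$$\textstyle d\in\mathbb Z_\ell\otimes\bigcap^rE.$$
The component of $d$ at a character is non-zero exactly when $\overline A_{r+1},\dots,\overline A_m$ are independent in that component. This happens exactly when the character has multiplicity $r$.

For $j\le r$ write the class of $A_j$ in $\Pi\otimes\Delta$ as $\sum_ky_{jk}\otimes w_k$. By multilinearity $\det(A_1,\dots,A_m)$ lies in $J^r$, and
$$\det(1-u\varphi\mid\Pi')\equiv\sum_{k_1,\dots,k_r}d(y_{1k_1},\dots,y_{rk_r})\prod_{j=1}^r(w_{k_j}-1)\pmod{J^{r+1}}.$$
The sum $\sum_ky_{jk}\otimes w_k$ represents $\beta(b_j)$. By Proposition 4.7 its image in $E^*\otimes\mathbb Z_\ell\otimes\Delta$ is $\eta\operatorname{Reg}_j$. So the right side of the congruence is $\eta^r\operatorname{Reg}_{L'}(d)$.

The ring $\mathbb Z_\ell[W]/J^{r+1}$ is finite over $\mathbb Z_\ell$, so the unit $\vartheta$ of Lemma 4.2(iii) has an image in it. Let $\vartheta_0\in R^*$ be its reduction modulo $J$, and put $\epsilon_{\ell,L'}=\eta^r\vartheta_0d$. We have shown that
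$$\Theta_{L'}=\operatorname{Reg}_{L'}(\epsilon_{\ell,L'})\quad\text{in }\mathbb Z_\ell[W]/J^{r+1},\qquad\mathbf e\,\epsilon_{\ell,L'}=\epsilon_{\ell,L'}.\tag{5.2}$$

Project (5.2) from $L'$ to $L$. We find that $\epsilon_{\ell,L'}$ is the preimage of the class of $\Theta_L$ under the map (5.1) tensored with $\mathbb Q_\ell$. Both this map and $\Theta_L$ are defined over $\mathbb Q$. Hence $\epsilon_{\ell,L'}$ is an element $\epsilon_L$ of $\mathbb Q\otimes\bigcap^rE$ which depends on neither $\ell$ nor $L'$.

This element is integral at every prime, so it lies in $\bigcap^rE$. Finally, $\mathbb Z[W]/J^{r+1}$ is a finitely generated abelian group. So the equations (5.2) for all $\ell$ give the congruence in (ii). $\square$

**Proof of Corollary 1.7.** By Proposition 4.4 the rank of $E$ is $r$. So for a suitably oriented basis, $\epsilon_K=h'\xi_1\wedge\dots\wedge\xi_r$ with a positive integer $h'$.

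The values of the form $d$ generate the ideal of maximal minors of $(\overline A_{r+1},\dots,\overline A_m)$. Hence the $\ell$-part of $h'$ is the order of the torsion subgroup of $\Pi_\varphi$. By duality this is the order of the torsion subgroup of $H^3(U,j_!\mathbb Z_\ell(2))$. That subgroup is the quotient of
$$H^2(U,j_!\mathbb Q_\ell/\mathbb Z_\ell(2))=H^2_{\mathcal M}(U,U_T;\mathbb Q_\ell/\mathbb Z_\ell(2))$$
by its maximal divisible subgroup. The equality follows from Theorem 2.5(i) and the five lemma; for $\ell=p$ note that $\Lambda(2)=0$ on the curve $U_T$.

By Proposition 4.4, the maximal divisible subgroup is the image of $H^2_{\mathcal M}(U,U_T;\mathbb Z(2))\otimes\mathbb Q_\ell/\mathbb Z_\ell$. So the quotient is the $\ell$-primary torsion of $H^3_{\mathcal M}(U,U_T;\mathbb Z(2))$. Therefore $h$ is finite and equals $h'$. This proves the congruence.

Given $n$, choose $L'$ so that $\psi$ modulo $p^n$ factors through $W$. The linear map $\mathbb Z[W]\to\mathbb Z/p^n$ with $w\mapsto\psi(w)^i$ kills $J^{i+1}$. It sends $(w_1-1)\cdots(w_i-1)$ to $i!\,\psi(w_1)\cdots\psi(w_i)$. Apply it to the congruence, and let $n$ tend to infinity. $\square$

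**Proof of Corollary 1.8.** We have $\bigcap^1E=E$. By (5.1), $\epsilon_L$ is characterized by the condition $\mathbf e\epsilon_L=\epsilon_L$ and the value $o_1(\epsilon_L)$.

Let $K\subseteq L_1\subseteq L$. A character of $\operatorname{Gal}(L_1/K)$ has the same multiplicity for $L_1$ as for $L$. The natural projection of group rings carries $\Theta_L$ to $\Theta_{L_1}$, and $o_1(\xi)$ to $o_1(N_{L/L_1}\xi)$. Hence $N_{L/L_1}\epsilon_L=\epsilon_{L_1}$.

Adding a place $v\notin S\cup T$ to $S$ adds no cycle to $\Gamma(D)$, so it does not change $E\otimes\mathbb Q$. It multiplies $\Theta_L$ by $P_v([v])$. This gives the second relation.

The product formula is the congruence of Theorem 1.6, read through (1.4.1). By class field theory, the groups $W$ for varying $L'$ separate the points of
$$\mathbb A_K^*\Big/K^*\prod_{v\notin S}\mathcal O_v^*.$$
Since $S$ has at least two elements, $K_{v_1}^*$ embeds in this group. So the formula determines the regulator.

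Finally let $K=\mathbf k(t)$ and $v_1=\infty$. The quotient of this group by the units at all finite places is $K_\infty^*/\mathbf k^*$. In this quotient, the divisor of zeros of a monic polynomial $f$ maps to $f^{-1}$. This gives the last formula. $\square$
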